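# Gorenstein projective modules need not be Gorenstein flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show in ZFC that a Gorenstein projective module need not be Gorenstein flat, even over a commutative coherent domain. The domain has cardinality $\aleph_\omega$, the least possible for a coherent counterexample. The method also gives negative answers to the related questions about flat Gorenstein projective, Ding projective, Ding injective and Gorenstein flat-cotorsion modules.

## 1. Introduction

Modules are left modules unless stated otherwise. A module is

- *Gorenstein projective* if it is a cycle module of a *totally acyclic* complex, that is, an acyclic complex $C$ of projectives with $\operatorname{Hom}(C,Q)$ acyclic for every projective $Q$. Requiring this for every flat $Q$ defines *Ding projective* modules.
- *Gorenstein flat* if it is a cycle module of an acyclic complex $F$ of flat modules with $E\otimes F$ acyclic for every injective right module $E$.
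- *Gorenstein injective* if it is a cycle module of an acyclic complex $I$ of injectives with $\operatorname{Hom}(E,I)$ acyclic for every injective $E$. Requiring this for every fp-injective $E$ defines *Ding injective* modules.
- *Gorenstein flat-cotorsion* if it is a cycle module of an acyclic complex $Y$ of flat cotorsion modules with $\operatorname{Hom}(Y,W)$ and $\operatorname{Hom}(W,Y)$ acyclic for every flat cotorsion $W$.

The following basic problem goes back at least to Holm [H].

> Is every Gorenstein projective module Gorenstein flat?

### Previous results

Holm [H] gave a positive answer for right coherent rings of finite left finitistic projective dimension. Christensen, Frankild and Holm [CFH] did so for right coherent rings whose flat modules have finite projective dimension.

Šaroch and Šťovíček [SS] proved an implication in the other direction over every ring: an acyclic complex of projectives that stays acyclic on tensoring with injectives is totally acyclic. Over right coherent rings, Ding projective modules are Gorenstein flat by character duality, and Gorenstein flat-cotorsion modules are Gorenstein flat by [CET].

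I could not search the literature, so this account is from memory. I have an uncertain recollection of a recent preprint that obtains a coherent counterexample from a strongly compact cardinal. I know of no earlier counterexample in ZFC.

### New results

All results below are theorems of ZFC. A commutative noetherian ring is called Gorenstein if all its localizations at primes are Gorenstein.

**Theorem A.** *Let $\Lambda$ be a commutative noetherian ring and $X$ a set of at least $\aleph_\omega$ indeterminates. Every Gorenstein projective $\Lambda[X]$-module is Gorenstein flat if and only if $\Lambda$ is Gorenstein.*

The rings $\Lambda[X]$ are coherent. Taking $\Lambda=\mathbb F_2[t^3,t^4,t^5]$ and $|X|=\aleph_\omega$ gives a counterexample over a coherent domain. No right coherent ring of smaller cardinality admits one (Remark 5.1).

**Theorem B.** *Each of the following exists over some ring of cardinality $\aleph_\omega$.*

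1. *A Gorenstein projective module that has infinite Gorenstein flat dimension, is not Ding projective, and has a localization that is not Gorenstein projective over the localized ring.*
2. *A flat Gorenstein projective module that is not projective.*
3. *A Ding projective module that is not Gorenstein flat.*
4. *A Gorenstein flat-cotorsion module that is not Gorenstein flat.*
5. *A Gorenstein injective module that is not Ding injective.*

*In (1) and (5) the ring can be taken commutative and coherent.*

### Method

Christensen and Thompson [CT, Theorem 5.1] divide a complex by a pure-acyclic pure subcomplex to obtain a pure-minimal quotient. This preserves the homology of all tensor products, but it need not preserve the homotopy type. Their motivating example uses a nonzero flat module with no nonzero maps to the ring.

Our construction gives an exact sequence of a similar shape. We first choose the quotient, built from a flat module with no maps *and no higher extensions* to projectives. We then enlarge it by a pure-acyclic pure subcomplex to obtain a totally acyclic complex.

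**Theorem C.** *Let $\Lambda$ be any ring, let $|X|\ge\aleph_\omega$, and put $R=\Lambda[X]$ and $R'=\Lambda[X^{\pm1}]$, with central indeterminates. For every acyclic complex $T$ of projective $\Lambda$-modules there is a degreewise pure exact sequence of $R$-complexes*
$$0\to K\to C\to R'\otimes_\Lambda T\to0$$
*with $K$ pure-acyclic and $C$ a totally acyclic complex of projective $R$-modules.*

The induction in Section 3 gains one cohomological degree for each aleph. This device is in the tradition of Osofsky, Mitchell, Gruson and Holt. Related constructions appear in work of Aoki and of Zelich on non-descendable faithfully flat maps. The input complexes in Section 5 follow Iyengar and Krause [IK].

## 2. Preliminaries

A complex $D$ is *pure-acyclic* if $N\otimes D$ is acyclic for every right module $N$. Equivalently, $\operatorname{Hom}(A,D)$ is acyclic for every finitely presented module $A$. Every complex is a directed union of bounded subcomplexes, so the tensor product of a pure-acyclic complex with any complex is acyclic.

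Besides standard homological algebra, we use the following results.

**(Q1)** If $D$ is pure-acyclic and $T$ is any complex of projectives, then $\operatorname{Hom}(T,D)$ is acyclic ([E, Theorem 3.6]; see [CT, Remark 1.8]).

**(Q2)** Let $\Lambda$ be commutative noetherian. If $\mathfrak m$ is maximal and $\operatorname{Ext}^i_\Lambda(\Lambda/\mathfrak m,\Lambda)=0$ for $i\gg0$, then $\Lambda_{\mathfrak m}$ is Gorenstein. If $\Lambda$ is Gorenstein, then so is $\Lambda[x]$, and every injective $\Lambda$-module is a direct sum of modules of finite flat dimension. These are classical facts from the theory of Matlis and Bass.

**(Q3)** Over a ring of cardinality at most $\aleph_n$, flat modules have projective dimension at most $n+1$ [GJ].

**(Q4)** Every complex embeds in a complex of cotorsion modules so that the quotient is a pure-acyclic complex of flat modules [G].

**(Q5)** An acyclic complex of cotorsion modules has cotorsion cycle modules [BCE].

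For an acyclic complex $C$, the modules $M_n(C)=\operatorname{Coker}(C_{n+1}\to C_n)$ are its cycle modules up to isomorphism. If $C$ consists of flat modules, then
$$\operatorname{Tor}_i(N,M_n(C))\cong H_{n+i}(N\otimes C)\qquad(i\ge1).\tag{2.1}$$
Analogous formulas hold for Ext when $C$ consists of projectives or injectives.

A Gorenstein flat module $M$ satisfies $\operatorname{Tor}_{>0}(E,M)=0$ for all injective $E$. So if $E\otimes C$ is not acyclic for some injective $E$, then some $M_n(C)$ is not Gorenstein flat.

**Lemma 2.1.** *Let $M$ be the colimit of a sequence $M^{(1)}\to M^{(2)}\to\cdots$. If $\operatorname{Ext}^i(M^{(n)},Y)=0$ whenever $i<n$, then $\operatorname{Ext}^i(M,Y)=0$ for all $i\geq0$.*

*Proof.* Fix $i$ and put $U=\bigoplus_{n>i}M^{(n)}$. There is an exact telescope sequence $0\to U\to U\to M\to0$, and $\operatorname{Ext}^j(U,Y)=0$ for $j\le i$. ∎

## 3. A vanishing theorem

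In this section $\Bbbk$ is $\mathbb Z$ or $\mathbb F_2$, and $\otimes=\otimes_\Bbbk$.

Let $\Phi$ be an additive functor from free $\Bbbk$-modules to $\Bbbk$-modules, and let $n\ge1$. Call $\Phi$ *$\aleph_n$-small* if each element of each $\Phi(W)$ comes from $\Phi(W')$ for some submodule $W'\subseteq W$ with $|W'|<\aleph_n$.

If $A$ is a commutative $\Bbbk$-free algebra, then $\Phi(A)$ is an $A$-module: $a$ acts as $\Phi(\mu_a)$, where $\mu_a$ is multiplication by $a$.

Fix algebra generators of $A$, and suppose that $\Phi$ is $\aleph_n$-small. Each $z\in\Phi(A)$ then comes from a subalgebra generated by a set of fewer than $\aleph_n$ generators. Call such a set a *support* of $z$. Functoriality gives
$$\Phi(\theta)z=z\quad\text{for every algebra endomorphism $\theta$ fixing a support of $z$ pointwise.}\tag{3.1}$$

**Proposition 3.1.** *For $n\ge1$, let $A_n\to B_n$ be a homomorphism of commutative $\Bbbk$-free algebras of cardinality at most $\aleph_n$. Assume that*
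$$\operatorname{Hom}_{A_n}(B_n,\Phi(A_n))=0\quad\text{for every $\aleph_n$-small }\Phi.\tag{$*$}$$
*Put $S=\bigotimes_nA_n$ and $L=\bigotimes_nB_n$. Then $\operatorname{Ext}^i_S(L,S\otimes V)=0$ for all $i\ge0$ and all $\Bbbk$-modules $V$.*

*Proof.* Put $S_n=A_1\otimes\dots\otimes A_n$ and $L_n=B_1\otimes\dots\otimes B_n$, with $S_0=L_0=\Bbbk$. We prove by induction on $n$ that
$$\operatorname{Ext}^i_{S_n}(L_n,S_n\otimes V)=0\quad\text{for all }i<n\text{ and all }V.\tag{3.2}$$

The case $n=0$ is vacuous. Let $n\geq1$. Choose a free $S_{n-1}$-resolution $P$ of $L_{n-1}$ whose terms have cardinality at most $\aleph_{n-1}$. For free $\Bbbk$-modules $W$ define
$$\Phi^q(W)=H^q\operatorname{Hom}_{S_{n-1}}(P,\;S_{n-1}\otimes W\otimes V).$$
By induction, $\Phi^q=0$ for $q<n-1$.

The values of any cocycle involve at most $\aleph_{n-1}$ elements of a basis of $W$. These span a direct summand $W'$, and the cocycle is also a cocycle with $W'$ in place of $W$. Hence each $\Phi^q$ is $\aleph_n$-small.

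Let $Q$ be a free $A_n$-resolution of $B_n$. All the algebras involved are $\Bbbk$-free, so $Q\otimes P$ is a free $S_n$-resolution of $L_n$. The first-quadrant double complex
$$\operatorname{Hom}_{A_n}\big(Q,\operatorname{Hom}_{S_{n-1}}(P,S_n\otimes V)\big)$$
gives a spectral sequence
$$E_2^{pq}=\operatorname{Ext}^p_{A_n}(B_n,\Phi^q(A_n))\ \Longrightarrow\ \operatorname{Ext}^{p+q}_{S_n}(L_n,S_n\otimes V).$$
The rows $q<n-1$ vanish, and $E_2^{0,n-1}=0$ by $(*)$. This proves (3.2).

Write $S=S_n\otimes S_{>n}$, where $S_{>n}$ is $\Bbbk$-flat. By flat base change and (3.2),
$$\operatorname{Ext}^i_S(S\otimes_{S_n}L_n,S\otimes V)\cong\operatorname{Ext}^i_{S_n}\big(L_n,S_n\otimes(S_{>n}\otimes V)\big)=0\qquad(i<n).$$
Since $L=\operatorname{colim}_n S\otimes_{S_n}L_n$, Lemma 2.1 finishes the proof. ∎

**Corollary 3.2.** *Let $|X|\ge\aleph_\omega$, $S=\mathbb Z[X]$ and $L=\mathbb Z[X^{\pm1}]$. Then $\operatorname{Ext}^i_S(L,S\otimes_{\mathbb Z} V)=0$ for all $i\geq 0$ and all abelian groups $V$.*

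*Proof.* Suppose first that $|X|=\aleph_\omega$. Partition $X$ into sets $X_n$ of cardinality $\aleph_n$, for $n\geq1$. We verify $(*)$ for $A_n=\mathbb Z[X_n]$ and $B_n=\mathbb Z[X_n^{\pm1}]$.

Let $f\colon B_n\to\Phi(A_n)$ be $A_n$-linear and let $z=f(b)$. Choose $x\in X_n$ outside a support of $z$. Let $\varepsilon$ be the algebra endomorphism of $A_n$ that sends $x$ to $0$ and fixes the other variables. Then $\varepsilon\mu_x=0$, so (3.1) gives
$$z=\Phi(\varepsilon)z=\Phi(\varepsilon)\Phi(\mu_x)f(x^{-1}b)=0.$$
Thus Proposition 3.1 applies.

In general, choose $X_*\subseteq X$ of cardinality $\aleph_\omega$ and put $L'=S[X_*^{-1}]$. Apply the first case to $X_*$ and the group $\mathbb Z[X\setminus X_*]\otimes V$. Flat base change gives $\operatorname{Ext}^*_S(L',S\otimes V)=0$. Dimension shifting along free $L'$-resolutions gives the same vanishing for every $L'$-module, in particular for $L$. ∎

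## 4. Proof of Theorem C

Let $S$ and $L$ be as in Corollary 3.2, so that $R=S\otimes_{\mathbb Z}\Lambda$. Choose a free $S$-resolution $P\to L$ and let $P'$ be the kernel of this map of complexes. Since $L$ is $S$-flat, $P'$ is acyclic with flat cycle modules. Hence $P'$ is pure-acyclic. Put
$$C=P\otimes_{\mathbb Z}T,\qquad K=P'\otimes_{\mathbb Z}T.$$
The terms of $C$ are projective $R$-modules.

**The pure sequence.** As $L$ is $\mathbb Z$-free, the sequence
$$0\to K\to C\to L\otimes_{\mathbb Z}T\to0$$
is exact. Its last term is $R'\otimes_\Lambda T$, a complex of flat $R$-modules, so the sequence is degreewise pure.

For a right $R$-module $N$, the complex
$$N\otimes_RK\cong P'\otimes_S(N\otimes_\Lambda T)$$
is acyclic, because $P'$ is pure-acyclic. Thus $K$ is pure-acyclic. As a complex of groups, $L\otimes_{\mathbb Z}T$ is a direct sum of copies of $T$. It follows that $C$ is acyclic.

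**Total acyclicity.** It suffices to test against free $R$-modules. These have the form $S\otimes_{\mathbb Z}V$ with $V$ a free $\Lambda$-module. Adjunction gives
$$\operatorname{Hom}_R(C,S\otimes_{\mathbb Z}V)\cong\operatorname{Hom}_\Lambda(T,D),\qquad D=\operatorname{Hom}_S(P,S\otimes_{\mathbb Z}V).$$
Let $A$ be a finitely presented $\Lambda$-module. Since $S$ is $\mathbb Z$-free and $\operatorname{Hom}_\Lambda(A,-)$ preserves direct sums,
$$\operatorname{Hom}_\Lambda(A,D)\cong\operatorname{Hom}_S\big(P,\;S\otimes_{\mathbb Z}\operatorname{Hom}_\Lambda(A,V)\big).$$
This complex is acyclic by Corollary 3.2. So $D$ is pure-acyclic over $\Lambda$, and $\operatorname{Hom}_\Lambda(T,D)$ is acyclic by (Q1). ∎

We record two properties of $C$. First, the pure sequence gives, for every right $R$-module $N$,
$$H(N\otimes_RC)\cong H\big(N[X^{-1}]\otimes_\Lambda T\big).\tag{4.1}$$
Second, $L\otimes_SP\to L$ is a free $L$-resolution of $L$, hence a homotopy equivalence. Therefore
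$$R'\otimes_RC\ \text{ is homotopy equivalent over $R'$ to }\ R'\otimes_\Lambda T.\tag{4.2}$$

## 5. Proof of Theorem A

Put $R=\Lambda[X]$ and $R'=\Lambda[X^{\pm1}]$.

**Suppose that $\Lambda$ is not Gorenstein.** Choose a maximal ideal $\mathfrak m$ with $\Lambda_{\mathfrak m}$ not Gorenstein. Let $\ell=\Lambda/\mathfrak m$, let $E$ be its injective envelope, and let $Q$ be a resolution of $\ell$ by finitely generated free modules.

Choose a semi-projective resolution $U\to\operatorname{Hom}_\Lambda(Q,\Lambda)$. Its cone $T$ is an acyclic complex of projectives. We claim that $E\otimes_\Lambda T$ is not acyclic. If it were, then
$$E\otimes^{\mathbf L}_\Lambda\mathbf R\!\operatorname{Hom}_\Lambda(\ell,\Lambda)\simeq E\otimes_\Lambda\operatorname{Hom}_\Lambda(Q,\Lambda)\cong\operatorname{Hom}_\Lambda(Q,E)\simeq\ell.$$
The object $\mathbf R\!\operatorname{Hom}_\Lambda(\ell,\Lambda)$ is represented by a complex of $\ell$-vector spaces, so it is a direct sum of shifts of $\ell$. By (Q2) there are infinitely many summands. The left side is therefore an infinite direct sum of shifts of $E\otimes_\Lambda^{\mathbf L}\ell$. Its total homology cannot have length one, which proves the claim.

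Apply Theorem C to $T$, and put $N=\operatorname{Hom}_\Lambda(R',E)$. This module is injective over $R'$, and hence over $R$, since $R'$ is $R$-flat. We have $N[X^{-1}]=N$, and $E$ is a direct summand of $N$ over $\Lambda$. By (4.1), $N\otimes_RC$ is not acyclic. So one of the Gorenstein projective modules $M_n(C)$ is not Gorenstein flat.

**Suppose that $\Lambda$ is Gorenstein.** Let $C$ be an acyclic complex of projective $R$-modules and $N$ an injective $R$-module. For finite $Y\subseteq X$, the ring $R$ is free over $\Lambda[Y]$. Over $\Lambda[Y]$, therefore, $N$ is injective and $C$ consists of projectives.

By (Q2), $N$ is a direct sum of $\Lambda[Y]$-modules of finite flat dimension. By (2.1), $N\otimes_{\Lambda[Y]}C$ is acyclic. Hence so is the directed colimit
$$N\otimes_RC=\operatorname{colim}_Y\,N\otimes_{\Lambda[Y]}C.$$
Thus every Gorenstein projective $R$-module is Gorenstein flat. ∎

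**Remark 5.1 (the cardinality is optimal).** This is the known argument of [CFH]. Let $R$ be right coherent with $|R|<\aleph_\omega$, and let $E$ be an injective right module. The character module $E^+$ is flat, so it has finite projective dimension by (Q3). For totally acyclic $C$, the complex $(E\otimes_RC)^+\cong\operatorname{Hom}_R(C,E^+)$ is then acyclic, and so is $E\otimes_RC$.

## 6. Proof of Theorem B

From now on $k=\mathbb F_2$, $(-)^*=\operatorname{Hom}_k(-,k)$ and $|X|=\aleph_\omega$.

### 6.1. An explicit example: part (1)

Let $\Lambda_0=k[u,v]/(u,v)^2$ and $\mathfrak m=(u,v)$. For each $j\in\mathbb Z$, let $T_j$ be free over $\Lambda_0$ on $w_0,w_1,\dots$, and set
$$\partial w_{2i}=uw_i,\qquad\partial w_{2i+1}=vw_i.$$
The cycles and boundaries both equal $\mathfrak mT$, so $T$ is acyclic. The following two complexes have nonzero homology in every degree.

- **The complex $\Lambda_0^*\otimes_{\Lambda_0}T$.** Let $1^*,u^*,v^*$ be the dual basis. The element $u^*\otimes w_1$ is a cycle, while all boundaries lie in the span of the $1^*\otimes w_i$.
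- **The complex $\operatorname{Hom}_{\Lambda_0}(T,\Lambda_0)$.** The map sending $w_0$ to $v$ and the other $w_i$ to $0$ is a cocycle, while every coboundary sends $w_0$ into $ku$.

Put $R_0=\Lambda_0[X]$ and $R_0'=\Lambda_0[X^{\pm1}]$. Let $C$ be the complex constructed from $T$ in Theorem C. The module $M=M_0(C)$ is Gorenstein projective.

The module $R_0^*\cong k[X]^*\otimes_k\Lambda_0^*$ is injective over $R_0$. The localization $k[X]^*[X^{-1}]$ is nonzero, because every variable fixes the functional "evaluate all variables at $1$". By (4.1),
$$H_j(R_0^*\otimes_{R_0}C)\cong k[X]^*[X^{-1}]\otimes_kH_j(\Lambda_0^*\otimes_{\Lambda_0}T)\ne0\quad\text{for all }j.\tag{6.1}$$
So $\operatorname{Tor}^{R_0}_i(R_0^*,M)\neq0$ for all $i\ge1$, and $M$ has infinite Gorenstein flat dimension.

By (4.2), for $i\ge1$,
$$\operatorname{Ext}^i_{R_0}(M,R_0')\cong\operatorname{Ext}^i_{R_0'}(M[X^{-1}],R_0')\cong H^i\operatorname{Hom}_{\Lambda_0}(T,R_0').$$
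This is nonzero because $\Lambda_0$ is a direct summand of $R_0'$ over $\Lambda_0$. Since $R_0'$ is $R_0$-flat, $M$ is not Ding projective. The same formula shows that $M[X^{-1}]$ is not Gorenstein projective over $R_0'$. ∎

**Remark.** Here $R_0'\otimes_{\Lambda_0}T$ is a pure-minimal quotient of $C$, exactly as in [CT, Theorem 5.1]. Indeed, let $Z$ be a pure-acyclic pure subcomplex of it. Then $Z/\mathfrak mZ$ is acyclic and embeds in a complex with zero differential. Hence $Z=\mathfrak mZ=\mathfrak m^2Z=0$.

### 6.2. A flat example: part (2)

We use a complex due to Canonaco, recorded in [P]. Let
$$\Lambda_1=k\langle t_0,t_1,\dots\rangle/(t_it_{i+1}:i\ge0),$$
and let $\widetilde T$ be the complex
$$0\to\Lambda_1\xrightarrow{\cdot t_0}\Lambda_1\xrightarrow{\cdot t_1}\Lambda_1\to\cdots$$
in homological degrees $0,-1,-2,\dots$.

The words with no subword $t_it_{i+1}$ form a basis of $\Lambda_1$. So right multiplication by $t_0$ is injective, and right multiplication by $t_{i+1}$ has kernel $\Lambda_1t_i$. Thus $\widetilde T$ is acyclic.

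Let $\widetilde C$ be the resulting totally acyclic complex over $\Lambda_1[X]$, and write $M_n=M_n(\widetilde C)$. Since $\widetilde T$ vanishes in positive degrees, (2.1) and (4.1) give $\operatorname{Tor}_1(N,M_0)=0$ for all $N$. So $M_0$ is flat and Gorenstein projective.

Suppose that $M_0$ is projective. Then $\operatorname{Ext}^1(M_{-1},M_0)=0$, as $M_{-1}$ is Gorenstein projective. The sequence $0\to M_0\to\widetilde C_{-1}\to M_{-1}\to0$ therefore splits, and $M_{-1}$ is projective.

Now let $N=k$, with each $t_i$ acting as $0$ and each $x\in X$ as $1$. Then
$$\operatorname{Tor}_1(N,M_{-1})\cong H_0(k\otimes_{\Lambda_1}\widetilde T)=k,$$
a contradiction. ∎

### 6.3. Ding projective modules: part (3)

Keep $R_0$ and $C$ from Section 6.1. Put $k[y]=k[y_1,y_2,\dots]$ and $\Delta=R_0\otimes_kk[y]$. View $R_0$ as the $\Delta$-module $\Delta/(y)$.

Let $G$ be a free $k[y]$-resolution of $k=k[y]/(y)$, and let $\bar G=k\otimes_{k[y]}G$. Then $D=C\otimes_kG$ is an acyclic complex of projective $\Delta$-modules. It has three further properties.

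**(a)** *$\operatorname{Hom}_\Delta(D,R_0\otimes_kV)$ is acyclic for every vector space $V$.*

This complex is isomorphic to $\operatorname{Hom}_k(\bar G,\operatorname{Hom}_{R_0}(C,R_0\otimes_kV))$, and $C$ is totally acyclic.

**(b)** *$\operatorname{Hom}_\Delta(D,F)$ is acyclic for every flat $\Delta$-module $F$.*

For a flat $k[y]$-module $F'$, the Koszul complex gives
$$\operatorname{Ext}^i_{k[y]}(k[y]/(y_1,\dots,y_n),F')=0\qquad(i<n).$$
By Lemma 2.1, $\operatorname{Hom}_{k[y]}(G,F')$ is acyclic.

Let $A$ be a finitely presented $R_0$-module. By Lazard's theorem, $\operatorname{Hom}_{R_0}(A,F)$ is a directed colimit of finite sums of copies of $\operatorname{Hom}_{R_0}(A,R_0)\otimes_kk[y]$, so it is $k[y]$-flat. Therefore
$$\operatorname{Hom}_{R_0}(A,\operatorname{Hom}_{k[y]}(G,F))\cong\operatorname{Hom}_{k[y]}(G,\operatorname{Hom}_{R_0}(A,F))$$
is acyclic. Thus $\operatorname{Hom}_{k[y]}(G,F)$ is pure-acyclic over $R_0$. Now apply (Q1) to
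$$\operatorname{Hom}_\Delta(D,F)\cong\operatorname{Hom}_{R_0}(C,\operatorname{Hom}_{k[y]}(G,F)).$$

**(c)** *$R_0^*\otimes_\Delta D$ is not acyclic.*

This complex is $(R_0^*\otimes_{R_0}C)\otimes_k\bar G$. The claim follows from (6.1), the equality $H_0(\bar G)=k$, and the Künneth formula.

Now form the triangular ring and idempotent
$$\Gamma=\begin{pmatrix}\Delta&R_0\\0&k\end{pmatrix},\qquad e=\begin{pmatrix}1&0\\0&0\end{pmatrix}.$$
View $\Delta$-modules as $\Gamma$-modules through the projection $\Gamma\to\Delta$. Then $\Delta\cong\Gamma e$, so $D$ is an acyclic complex of projective $\Gamma$-modules. For every $\Gamma$-module $F$ we have $\operatorname{Hom}_\Gamma(D,F)=\operatorname{Hom}_\Delta(D,eF)$.

There is an exact sequence of $\Delta$-$\Gamma$-bimodules
$$0\to R_0\otimes_k(1-e)\Gamma\to e\Gamma\to\Delta\to0.$$
Tensoring it with a flat $\Gamma$-module $F$ gives an exact sequence
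$$0\to R_0\otimes_k(1-e)F\to eF\to\Delta\otimes_\Gamma F\to0,$$
whose last term is $\Delta$-flat. By (a) and (b), $\operatorname{Hom}_\Gamma(D,F)$ is acyclic. So all the modules $M_n(D)$ are Ding projective over $\Gamma$.

The right $\Gamma$-module $\Gamma^*$ is injective, and
$$\Gamma^*\otimes_\Gamma D\cong(e\Gamma)^*\otimes_\Delta D\cong(\Delta^*\oplus R_0^*)\otimes_\Delta D.$$
This is not acyclic, by (c). Hence some $M_n(D)$ is not Gorenstein flat. ∎

### 6.4. Gorenstein flat-cotorsion modules: part (4)

By (Q4) there is an exact sequence of $\Gamma$-complexes
$$0\to D\to Y\to Z\to0$$
in which $Y$ consists of cotorsion modules and $Z$ is a pure-acyclic complex of flat modules. Then $Y$ is an acyclic complex of flat cotorsion modules.

Let $W$ be flat and cotorsion. By (Q5), $\operatorname{Hom}(W,Y)$ is acyclic. The terms and cycles of $Z$ are flat, so $\operatorname{Hom}(Z,W)$ is acyclic and the sequence
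$$0\to\operatorname{Hom}(Z,W)\to\operatorname{Hom}(Y,W)\to\operatorname{Hom}(D,W)\to0$$
is exact. Its last term is acyclic by Section 6.3, hence so is its middle term. Thus all the modules $M_n(Y)$ are Gorenstein flat-cotorsion.

The sequence $0\to D\to Y\to Z\to0$ is degreewise pure and $Z$ is pure-acyclic. Therefore
$$H(\Gamma^*\otimes_\Gamma Y)\cong H(\Gamma^*\otimes_\Gamma D)\neq0,$$
and some $M_n(Y)$ is not Gorenstein flat. ∎

### 6.5. Ding injective modules: part (5)

**Lemma 6.1.** *There are Boolean rings $S\subseteq L$ of cardinality $\aleph_\omega$ with $\operatorname{Ext}^i_S(L,S)=0$ for all $i\ge0$.*

*Proof.* For $n\geq1$, let $A_n$ be the commutative $k$-algebra generated by idempotents $e_{j\alpha}$, for $j,\alpha<\omega_n$, subject to $e_{j\alpha}e_{j\beta}=0$ for $\alpha\ne\beta$. Obtain $B_n$ by adjoining commuting idempotents $q_j$ with
$$q_je_{j\alpha}=e_{j\alpha}\quad(\alpha\text{ even}),\qquad q_je_{j\alpha}=0\quad(\alpha\text{ odd}).$$

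The map $A_n\to B_n$ is a tensor product of maps indexed by $j$. The source of the $j$th map is spanned by $1$ and the $e_{j\alpha}$. These elements are linearly independent in the target: map it to $k^{\omega_n}$, sending $e_{j\alpha}$ to the indicator of $\{\alpha\}$ and $q_j$ to the indicator of the even ordinals. Hence $A_n\to B_n$ is injective.

We verify $(*)$. Let $f\colon B_n\to\Phi(A_n)$ be $A_n$-linear and let $z=f(b)$. Fix a support of $z$, and choose $j$ so that it contains no $e_{j\alpha}$. Put $z'=f(q_jb)$. Choose an even $\alpha$ and an odd $\beta$ with $e_{j\alpha}$ and $e_{j\beta}$ outside a support of $z'$. Linearity of $f$ gives
$$e_{j\alpha}z'=e_{j\alpha}z,\qquad e_{j\beta}z'=0.$$

Let $\sigma$ be the automorphism of $A_n$ that interchanges $e_{j\alpha}$ and $e_{j\beta}$ and fixes the other generators. Applying $\Phi(\sigma)$ to the second equation and using (3.1) gives $e_{j\alpha}z'=0$. So $e_{j\alpha}z=0$.

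Let $\varepsilon$ be the algebra endomorphism that sends $e_{j\alpha}$ to $1$, sends $e_{j\gamma}$ to $0$ for $\gamma\ne\alpha$, and fixes the other generators. Then $\varepsilon\mu_{e_{j\alpha}}=\varepsilon$, so
$$z=\Phi(\varepsilon)z=\Phi(\varepsilon)(e_{j\alpha}z)=0.$$

Proposition 3.1 now applies. The rings $S\subseteq L$ are Boolean because they are commutative $\mathbb F_2$-algebras generated by idempotents. ∎

Take these $S$ and $L$, and recall that every module over a Boolean ring is flat. The commutative ring $R_1=\Lambda_0\otimes_kS$ is coherent, being finite free over the coherent ring $S$.

Let $J$ be an injective resolution of the $S$-module $S$. With $T$ as in Section 6.1, put
$$I=\operatorname{Hom}_k(T,J).$$
The terms of $I$ are products of the injective $R_1$-modules $\operatorname{Hom}_k(\Lambda_0,J^i)\cong\operatorname{Hom}_S(R_1,J^i)$. The complex $I$ is acyclic because $T$ is contractible over $k$. For every $R_1$-module $N$,
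$$\operatorname{Hom}_{R_1}(N,I)\cong\operatorname{Hom}_S(N\otimes_{\Lambda_0}T,J).\tag{6.2}$$

By Lemma 6.1, $\operatorname{Hom}_S(L,J)$ is acyclic. It consists of injective $L$-modules and lies in cohomological degrees $\ge0$, so it is contractible over $L$. By adjunction, $\operatorname{Hom}_S(U,J)$ is acyclic for every complex $U$ of $L$-modules.

Let $N$ be injective over $R_1$. The $R_1$-linear map $N\to L\otimes_SN$ is injective, since $N$ is $S$-flat, and so it splits. Thus $N\otimes_{\Lambda_0}T$ is a direct summand over $S$ of a complex of $L$-modules. By (6.2), $\operatorname{Hom}_{R_1}(N,I)$ is acyclic. Hence the cycle modules of $I$ are Gorenstein injective.

Now take $N=\Lambda_0^*\otimes_kS$. It embeds in the injective module $\Lambda_0^*\otimes_kJ^0\cong\operatorname{Hom}_k(\Lambda_0,J^0)$. Tensoring this embedding with an $R_1$-module $A$ gives
$$(A\otimes_{\Lambda_0}\Lambda_0^*)\otimes_S(S\to J^0),$$
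which is injective. So $N$ is a pure submodule of an injective module, and is therefore fp-injective.

By (6.2),
$$\operatorname{Hom}_{R_1}(N,I)\cong\operatorname{Hom}_k(\Lambda_0^*\otimes_{\Lambda_0}T,\;J).$$
Both arguments on the right are complexes of vector spaces with nonzero homology, so this complex is not acyclic. Hence $\operatorname{Ext}^1_{R_1}(N,Z)\ne0$ for some cycle module $Z$ of $I$. This module is Gorenstein injective but not Ding injective. ∎

**Scope.** These results answer the questions for general rings. They do not decide the restricted problem for noetherian rings, or for non-coherent rings of cardinality below $\aleph_\omega$.
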